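\documentclass[a4paper,12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\title{On groups with a law which act properly on finite-dimensional CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\maketitle

\begin{abstract}
We prove that a group which satisfies a law and acts properly on a complete CAT(0) space of finite dimension is virtually solvable modulo a locally finite normal subgroup.
Parabolic isometries are allowed, and neither local compactness nor a lower curvature bound is assumed.
In particular, the fundamental group of a complete Riemannian manifold of nonpositive curvature either is virtually solvable or satisfies no law,
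as Platonov proved for linear groups.
\end{abstract}

\section{Introduction}

Complete CAT(0) spaces include trees, Euclidean buildings and Hadamard manifolds, that is, complete simply connected Riemannian manifolds of nonpositive sectional curvature.
Discrete subgroups of $\mathrm{GL}_k(\R)$ act properly on Hadamard manifolds.
It is a classical problem to decide which theorems on linear groups remain true for all groups acting properly on such spaces.

A group $G$ {\it satisfies a law} if there is a nontrivial reduced word $w(x_1,\ldots,x_k)$ with $w(g_1,\ldots,g_k)=1$ for all $g_1,\ldots,g_k\in G$.
Virtually solvable groups, groups of bounded exponent and $k$-Engel groups are examples.
A group with a law has no non-abelian free subgroup, but it need not be amenable.
By a theorem of Platonov, a linear group with a law is virtually solvable (\cite{Platonov}).
In characteristic zero this was later strengthened to the Tits alternative (\cite{Tits}).

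In nonpositive curvature, results of this kind are known under additional assumptions on the space or on the law.
The fundamental group of a non-flat complete manifold of finite volume and bounded nonpositive curvature contains a non-abelian free group (\cite{BE}).
The Tits alternative holds for groups acting with stabilizers of bounded order on finite-dimensional CAT(0) cube complexes (\cite{SW}) and on CAT(0) triangle complexes (\cite{OP}).
Hou, Izeki, Ji, Karlsson and Wu recently settled the case of the law $x^N=1$:
a finitely generated group of bounded exponent fixes a point whenever it acts on a complete CAT(0) space of finite dimension (\cite{HIJKW}; see also \cite{Schillewaert}).

In this article, we settle the case of an arbitrary law, for all proper actions in finite dimension.
All actions are by isometries.
An action of $G$ on $X$ is {\it proper} if every $x\in X$ has a neighborhood $U$ such that $gU\cap U\neq\emptyset$ for only finitely many $g\in G$.
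Equivalently, orbits are discrete and stabilizers are finite.
For a CAT(0) space $X$, we write $\dim(X)$ for the supremum of the topological dimensions of its compact subsets.
This is the geometric dimension of \cite{Kleiner}.
The {\it elementary amenable} groups form the smallest class which contains the finite groups and the abelian groups and is closed under subgroups, quotients, extensions and directed unions.
We write $h(A)$ for the Hirsch length of such a group $A$ (\cite{Hillman}).

\begin{theorem}\label{main}
Let $G$ be a group acting properly on a complete CAT(0) space $X$ with $\dim(X)\leq n<\infty$.
If $G$ satisfies a law, then $G$ is elementary amenable and $h(G)\leq n$.
\end{theorem}

The structure of such groups is described by the following theorem of Hillman and Linnell.

\begin{theorem}[\cite{HL}]\label{HL}
For every $n$ there is an integer $m(n)$ with the following property.
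Let $A$ be an elementary amenable group with $h(A)\leq n$, and let $T$ be its largest locally finite normal subgroup.
Then $A/T$ has a solvable normal subgroup whose index and derived length are at most $m(n)$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[$(1)$] A group acting properly on a complete CAT(0) space of finite dimension either satisfies no law, or is virtually solvable modulo a locally finite normal subgroup.
\item[$(2)$] The fundamental group of a complete Riemannian $n$-manifold of nonpositive sectional curvature either satisfies no law, or has a solvable subgroup of index at most $m(n)$ and Hirsch length at most $n$.
\item[$(3)$] A discrete group of isometries of a Hadamard manifold satisfies a law if and only if it is virtually solvable.
\end{itemize}
\end{corollary}

Thus Platonov's theorem holds for discrete groups on every Hadamard manifold.
As far as we know, this was open even for torsion-free groups.
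We do not obtain free subgroups, so Corollary~\ref{cor} is the part of the Tits alternative that concerns laws, and not the whole of it.
Remark~\ref{sharp} shows that finite dimension is needed, and that the locally finite subgroup in $(1)$ cannot be omitted.

The difficulty lies in subgroups which have almost fixed points but no fixed point.
With a lower curvature bound these are controlled by the Margulis lemma.
Without one they can be complicated: every group acting properly on a complete CAT(0) space $Y$ acts properly, with almost fixed points, on the warped product $\R\times_{e^t}Y$.
Our substitute is Proposition~\ref{contraction}.
It says that, in the presence of a law, the values of one fixed word $v$ on any finite set have much smaller displacement than the set itself, after a controlled change of base point.
We then show that in a suitably chosen counterexample, the values of $v$ on words of bounded length again generate a counterexample.
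Iterating contradicts discreteness, as in Zassenhaus's classical argument for Lie groups.

Several ingredients come from earlier work.
Lemma~\ref{drift} adapts the block swap argument of \cite{HIJKW} from $x^N$ to an arbitrary word.
Proposition~\ref{flat} follows the way in which Izeki's theorem \cite{Izeki} and ultralimits are used in \cite{IK} and \cite{HIJKW}.
Inductions on dimension in which a group with no homomorphism to $\R$ acts trivially on a Euclidean factor appear in \cite{Kato} for semi-simple actions and in \cite{HIJKW} for general actions.
We use this device in Proposition~\ref{increase}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Isometries of CAT(0) spaces and groups with a law}

We first collect the known facts that we need, and then prove two statements about groups with a law, Propositions~\ref{contraction} and~\ref{increase}.
Actions in this section need not be proper.
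Ultralimits are taken along a fixed non-principal ultrafilter on $\mathbb{N}$.

\begin{lemma}\label{dimension}
Let $X$ be a complete CAT(0) space with $\dim(X)\leq n$.
\begin{itemize}
\item[$(1)$] {\rm (\cite{Kleiner}, Theorem A)} $\dim(X)$ is the largest $k$ such that the singular homology $H_k(U,V)$ is nonzero for some open sets $V\subset U\subset X$.
In particular, $\dim(\R\times X)>\dim(X)$.
\item[$(2)$] {\rm (\cite{CL}, \cite{IK})} Every ultralimit of rescaled pointed copies of $X$ is a complete CAT(0) space of dimension at most $n$.
\item[$(3)$] {\rm (Helly's theorem, \cite{Ivanov})} If any $n+1$ members of a finite family of convex subsets of $X$ have a common point, then the whole family has a common point.
\end{itemize}
\end{lemma}

\begin{lemma}\label{convex}
Let $X$ be a complete CAT(0) space.
\begin{itemize}
\item[$(1)$] {\rm (\cite{BH}, II.2.14)} The union of the lines parallel to a geodesic line $c\colon\R\to X$ is a closed convex subset of the form $\R\times Y$.
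An isometry with bounded displacement along $c$ preserves this subset, and acts on it by a translation of $\R$ and an isometry of $Y$.
\item[$(2)$] {\rm (\cite{LS})} Every $1$-Lipschitz map from a subset of $\R^r$ to $X$ has a $1$-Lipschitz extension to $\R^r$.
\item[$(3)$] Let $f\colon X\to[0,\infty)$ be convex and continuous.
There is a $1$-Lipschitz map $P\colon X\to X$ such that for all $x,y\in X$,
\[
f(Px)\leq f(x),\qquad d(x,Px)\leq\sqrt{2f(x)},
\]
\[
f(y)\geq f(Px)-\sqrt{2f(x)}\,d(Px,y).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We explain $(3)$.
The function $f+\frac12 d(x,\cdot)^2$ has a unique minimizer $Px$, and $P$ is $1$-Lipschitz (\cite{Bacak}, Section 2.2).
Comparing $Px$ with $x$ gives the first two inequalities.
Comparing it with the point at parameter $t\in(0,1]$ on the geodesic from $Px$ to $y$ gives
\[
f(Px)+\tfrac12 d(x,Px)^2\leq (1-t)f(Px)+tf(y)+\tfrac12\bigl(d(x,Px)+t\,d(Px,y)\bigr)^2 .
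\]
The terms of first order in $t$ give the third inequality.
\end{proof}

\begin{lemma}\label{linear}
\begin{itemize}
\item[$(1)$] {\rm (\cite{Platonov}; \cite{Wehrfritz}, Chapters 3 and 10)} A subgroup of $\mathrm{GL}_n(\mathbb{C})$ with a law has a triangularizable subgroup whose index is bounded in terms of $n$.
\item[$(2)$] There is an integer $J=J(n)\geq 1$ such that the word
\[
v(x_1,x_2,x_3,x_4)=\bigl[[x_1^J,x_2^J],[x_3^J,x_4^J]\bigr]
\]
vanishes on every group of isometries of $\R^k$, $k\leq n$, which satisfies a law.
Every such group is virtually solvable.
\end{itemize}
\end{lemma}

\begin{proof}
We deduce $(2)$ from $(1)$.
A subgroup of $\mathrm{O}(k)$ which is triangularizable over $\mathbb{C}$ is abelian.
Hence the group of linear parts has an abelian subgroup of bounded index, and the group itself is virtually solvable.
Let $J$ be the factorial of the bound.
Then $J$-th powers have commuting linear parts, so their commutators are translations.
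\end{proof}

Let a finitely generated group $\Gamma$ act on a metric space $Y$, and let $\mu$ be the uniform measure on a finite symmetric generating set.
If $g_t$ is a random element with distribution $\mu^{*t}$ and $o\in Y$, then $d(o,g_to)/t$ converges in probability to a constant, by the subadditive ergodic theorem.
This constant is the {\it drift}.

\begin{theorem}[\cite{Izeki}, Theorem A]\label{Izeki}
Suppose that $Y$ is a complete CAT(0) space of finite dimension and that the drift is zero.
Then $\Gamma$ fixes a point of the visual boundary $\partial Y$, or preserves a convex subset isometric to $\R^k$ for some $k\geq0$.
\end{theorem}

\begin{lemma}\label{drift}
If $\Gamma$ satisfies a law and $Y$ is CAT(0), then the drift is zero.
\end{lemma}

\begin{proof}
In the given law, we replace every variable $x_i$ by a product $x_i'x_i''$ of two new variables.
We obtain a law, of length $k\geq2$ say, in which any two consecutive letters involve different variables.

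We substitute independent random elements with distribution $\mu^{*t}$ for the variables.
The letters become elements $a_1,\ldots,a_k$ with $a_1\cdots a_k=1$.
Since $\mu$ is symmetric, each $a_j$ has distribution $\mu^{*t}$ and each $a_ja_{j+1}$ has distribution $\mu^{*2t}$.
Let $\ell$ be the drift, and let $p_j=a_1\cdots a_jo$ for $0\leq j\leq k$.
Then, in probability,
\[
d(p_{j-1},p_j)/t\to\ell\quad(1\leq j\leq k),\qquad d(p_{j-1},p_{j+1})/t\to2\ell\quad(1\leq j<k).
\]
We choose one outcome for each $t$ so that all these limits hold.
In the ultralimit of $(Y,d/t,o)$, the broken geodesic through the limits of $p_0,\ldots,p_k$ is a local geodesic of length $k\ell$.
A local geodesic in a CAT(0) space is a geodesic (\cite{BH}, II.1.4).
Since $p_k=p_0$, we have $\ell=0$.
\end{proof}

For a nonempty finite set $S$ of isometries, let
\[
f_S(x)=\max_{s\in S}d(x,sx).
\]
On a CAT(0) space this function is convex and $2$-Lipschitz.

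Let a group $\Gamma$ act on metric spaces $Y$ and $Z$.
We write $Z\prec Y$ {\it up to scale} if, for all finite sets $A\subset Z$, $F\subset\Gamma$ and every $\varepsilon>0$, there are $\lambda>0$ and a map $\iota\colon A\to Y$ such that
\[
\bigl|\lambda\, d(\iota(p),g\,\iota(q))-d(p,gq)\bigr|<\varepsilon\qquad(p,q\in A,\ g\in F).
\]
We write $Z\prec Y$ if we can always take $\lambda=1$.
Both relations are transitive, and are preserved by taking the product of both sides with a fixed $\Gamma$-space.
If $Z\prec Y$, then $\inf_Y f_S\leq\inf_Z f_S$ for every $S$.
If $\Gamma$ acts coordinatewise on an ultralimit of pointed copies of $Y$, then every invariant subset $Z$ of the ultralimit satisfies $Z\prec Y$.
If the copies are rescaled, then $Z\prec Y$ up to scale.

\begin{proposition}\label{flat}
Let $\Gamma$ be a finitely generated group with a law, acting on a complete CAT(0) space $Y$ of finite dimension.
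Then $\Gamma$ acts on a Euclidean space $E$ with $\dim(E)\leq\dim(Y)$ and $E\prec Y$.
\end{proposition}

\begin{proof}
We use induction on $\dim(Y)$.
If $\Gamma$ preserves a convex Euclidean subspace, we take it as $E$.
This covers the case $\dim(Y)=0$, in which $Y$ is a point.

Otherwise $\Gamma$ fixes the endpoint of a geodesic ray $c$, by Lemma~\ref{drift} and Theorem~\ref{Izeki}.
Every element has bounded displacement along $c$.
Hence $\Gamma$ acts on the ultralimit of $(Y,c(i))$, and every element has bounded displacement along the line $t\mapsto (c(i+t))_i$.
By Lemma~\ref{convex} $(1)$, the ultralimit contains an invariant closed convex subset $\R\times Y_1$, on which the action splits.
By Lemma~\ref{dimension}, $\dim(Y_1)<\dim(Y)$.
The inductive hypothesis gives $E_1\prec Y_1$, and then $\R\times E_1\prec\R\times Y_1\prec Y$.
\end{proof}

{\it For the rest of this section, $G$ is a group with a law, acting on a complete CAT(0) space $X$ with $\dim(X)\leq n$.}
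For $S\subset G$, let $v(S)$ be the set of values on $S\times S\times S\times S$ of the word $v$ in Lemma~\ref{linear}.

\begin{proposition}\label{contraction}
For every $\varepsilon>0$ there is $C>0$ with the following property.
For every nonempty finite set $S\subset G$ and every $x\in X$, there is $y\in X$ with
\[
d(x,y)\leq Cf_S(x)\qquad\text{and}\qquad f_{v(S)}(y)\leq\varepsilon f_S(x).
\]
\end{proposition}

\begin{proof}
Suppose that the statement fails for each $C=i\in\mathbb{N}$, for some $S_i$ and $x_i$.
Then $\delta_i=f_{S_i}(x_i)$ is positive, and the convex sets
\[
\{y\in X\mid d(x_i,y)\leq i\delta_i,\ d(y,gy)\leq\varepsilon\delta_i\},\qquad g\in v(S_i),
\]
have no common point.
By Helly's theorem, this is already true for $n+1$ elements $g_{0,i},\ldots,g_{n,i}$ of $v(S_i)$.
Each $g_{j,i}$ is the value of $v$ on four elements of $S_i$, so we obtain $4(n+1)$ sequences in $G$.

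These sequences define isometries of the ultralimit $Z$ of $(X,d/\delta_i,x_i)$.
The group $\Gamma$ which they generate is a quotient of a subgroup of $G^{\mathbb{N}}$, so it satisfies a law.
The elements $g_j=(g_{j,i})_i$ are values of $v$ on $\Gamma$, and every point of $Z$ is moved at least $\varepsilon$ by one of $g_0,\ldots,g_n$.

On the other hand, Proposition~\ref{flat} gives a Euclidean space $E\prec Z$ of dimension at most $n$.
By Lemma~\ref{linear}, all $g_j$ act trivially on $E$.
Hence $\inf_Z f_{\{g_0,\ldots,g_n\}}=0$, a contradiction.
\end{proof}

It is important that $C$ does not depend on the cardinality of $S$.

The second statement will be used to eliminate torsion.
For a finitely generated subgroup $H<G$, let $\rho(H)$ be the largest $r$ such that $\R^r\prec X$ up to scale, where $H$ acts {\it trivially} on $\R^r$.
This condition always holds for $r=0$, since $\lambda$ may be small.
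If it holds for $r$, then an ultralimit of rescaled copies of $X$ contains $\R^r$.
Hence
\[
0\leq\rho(H)\leq n,\qquad\text{and}\qquad \rho(H')\geq\rho(H)\ \text{ if }H'<H.
\]
The next lemma shows that these $r$ flat directions can still be found at the scale of the displacement of $H$, however small that scale is.

\begin{lemma}\label{zoom}
Let $H<G$ be generated by a finite set $S$, and let $r=\rho(H)$.
Suppose that $H$ has no fixed point in $X$.
Then $H$ acts by translations on $\R^r$ and by isometries on a complete CAT(0) space $Y$ with $\dim(Y)\leq n$, in such a way that $f_S\geq1$ on $\R^r\times Y$, and $\R^r\times Y\prec X$ up to scale.
\end{lemma}

\begin{proof}
Let $I=[-1,1]^r$.
We apply the definition of $\rho$ to a finite $(1/i)$-dense subset of $I$, with an error so small that $\iota$ is $(1+1/i)$-Lipschitz for the metric $\lambda d$.
We divide $\lambda$ by $1+1/i$ and use Lemma~\ref{convex} $(2)$.
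This gives rescaled copies $X_i=(X,d_i)$ of $X$ and $1$-Lipschitz maps $\varphi_i\colon I\to X_i$ such that, uniformly on $I$,
\[
d_i(\varphi_i(u),\varphi_i(u'))\to|u-u'|\qquad\text{and}\qquad f_i(\varphi_i(u))\to0.
\]
Here $f_i$ denotes $f_S$ measured in $X_i$.
It is positive everywhere, since $H$ has no fixed point.

Let $\psi_i$ be the composition of $\varphi_i$ with the map $P$ of Lemma~\ref{convex} $(3)$ for $f_i$.
Then $\psi_i$ is $1$-Lipschitz and has the same two properties.
Moreover, there are $\eta_i\to0$ such that
\begin{equation}\label{slope}
f_i(y)\geq f_i(\psi_i(u))-\eta_i\,d_i(\psi_i(u),y)\qquad(u\in I,\ y\in X_i).
\end{equation}

We first choose a point at which $\psi_i$ behaves well at all scales.
If $r=0$, we let $u_i$ be the only point of $I$.
Let $r\geq 1$, and let $e_1,\ldots,e_r$ be the standard basis.
For $u\in I$, let $u^{(j)}$ be obtained from $u$ by replacing the $j$-th coordinate with $-1$, and put
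\[
b_{ij}(u)=d_i\bigl(\psi_i(u^{(j)}),\psi_i(u)\bigr),\qquad D_i=\sum_{j=1}^r(1-\partial_jb_{ij}).
\]
The function $b_{ij}$ is Lipschitz, and is $1$-Lipschitz on lines parallel to $e_j$.
So each summand of $D_i$ is defined almost everywhere and is nonnegative.
Along a segment crossing $I$ in the direction $e_j$, the increment of $b_{ij}$ tends to $2$ uniformly.
Hence $\int_I D_i\to0$.
We extend $D_i$ by zero to $\R^r$.
By the Hardy--Littlewood maximal inequality, there are $u_i\in[-\frac12,\frac12]^r$ and $\alpha_i\to0$ such that the average of $D_i$ over every ball centered at $u_i$ is at most $\alpha_i$.

We next rescale at this point.
Let $\sigma_i=f_i(\psi_i(u_i))$, so that $\sigma_i>0$ and $\sigma_i\to0$.
The group $H$ acts on the ultralimit $Z$ of $(X,d_i/\sigma_i,\psi_i(u_i))$, and
\[
\Psi(u)=\bigl(\psi_i(u_i+\sigma_iu)\bigr)_i
\]
defines a $1$-Lipschitz map $\Psi\colon\R^r\to Z$.
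By \eqref{slope} at $u_i$, we have $f_S\geq1$ on $Z$.
By \eqref{slope} at $u_i+\sigma_iu$ with $y=\psi_i(u_i)$, we have $f_S(\Psi(u))\leq1$.

We claim that $\Psi$ is isometric on every line parallel to a coordinate axis.
Fix $j$ and $t>0$, and let
\[
\Delta_i(u)=t-\sigma_i^{-1}d_i\bigl(\psi_i(u_i+\sigma_iu),\psi_i(u_i+\sigma_i(u+te_j))\bigr).
\]
On any ball $B_R$ about the origin, $\Delta_i$ is defined for large $i$, and it is nonnegative and $2$-Lipschitz.
The distance in this formula is at least the corresponding increment of $b_{ij}$.
Therefore, for almost every $u$,
\[
\Delta_i(u)\leq\int_0^tD_i\bigl(u_i+\sigma_i(u+se_j)\bigr)\,ds .
\]
It follows that $\int_{B_R}\Delta_i\leq t\,\mathrm{vol}(B_{R+t})\,\alpha_i\to0$.
Thus $\Delta_i\to0$ pointwise, which proves the claim.

Finally we split off $\R^r$.
Every element of $H$ has bounded displacement on the image of $\Psi$.
By Lemma~\ref{convex} $(1)$, the parallel set $\R\times Y_1$ of the line $t\mapsto\Psi(te_1)$ is $H$-invariant, and $H$ acts on the first factor by translations.
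All lines $t\mapsto\Psi(u+te_1)$ stay at bounded distance from this line.
Hence $\Psi=(a,\Psi_1)$, where $\Psi_1$ does not depend on the first coordinate and $a(u+te_1)=a(u)+t$.
Since $a$ is $1$-Lipschitz,
\[
|a(u)-a(u')+t|\leq|u-u'+te_1|\qquad\text{for all }t\in\R .
\]
Letting $t\to\pm\infty$, we see that $a$ is the first coordinate plus a constant.
So $\Psi_1\colon\R^{r-1}\to Y_1$ is again $1$-Lipschitz and isometric on coordinate lines, and every element of $H$ has bounded displacement on its image.
After $r$ such steps we obtain an invariant closed convex subset $\R^r\times Y$ of $Z$, which has the required properties.
\end{proof}

\begin{proposition}\label{increase}
Let $H<G$ be finitely generated.
Suppose that $H$ has no fixed point in $X$ and no nonzero homomorphism to $\R$.
Then $H$ has a normal subgroup $N$ such that $H/N$ is virtually solvable and $\rho(H')>\rho(H)$ for every finitely generated $H'<N$.
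\end{proposition}

\begin{proof}
We take $S$, $r$ and $Y$ as in Lemma~\ref{zoom}.
The action on $\R^r$ is trivial by assumption, so $f_S\geq1$ on $Y$.
Let $E\prec Y$ be given by Proposition~\ref{flat}.
Then $f_S\geq1$ on $E$, so $\dim(E)\geq1$.
Let $N$ be the kernel of the action on $E$.
By Lemma~\ref{linear}, $H/N$ is virtually solvable.
The group $N$ acts trivially on $\R^r\times E$, and $\R^r\times E\prec X$ up to scale.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications to proper actions}

In this section, $G$ and $X$ are as in Theorem~\ref{main}, and $G$ satisfies a law.
We may assume $n\geq1$.
We abbreviate ``elementary amenable'' to EA.
Since the class is closed under directed unions, every non-EA group has a finitely generated non-EA subgroup.

Hirsch length is additive in extensions and monotone under passing to subgroups.
It equals the rank for torsion-free abelian groups, and vanishes exactly for locally finite groups (\cite{Hillman}).
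For an EA group it equals the homological dimension over $\Q$ (\cite{Stammbach} for solvable groups; see \cite{BK} for the general case).

\begin{lemma}\label{Hirsch}
Every EA subgroup $A<G$ satisfies $h(A)\leq n$.
\end{lemma}

\begin{proof}
Let $V$ be a $\Q A$-module and let $k>n$.
We show that $H_k(A;V)=0$.
Since $X$ is contractible, this group is the Borel equivariant homology $H_k^A(X;V)$.

By properness, every $x\in X$ is the center of an open ball $B$ which is disjoint from $aB$ unless $a$ lies in the finite stabilizer $A_x$.
For an $A$-invariant open set $W$, excision gives
\[
H_k^A(W\cup AB,W;V)\cong H_k^{A_x}(B,B\cap W;V)\cong\bigl(H_k(B,B\cap W;\Q)\otimes V\bigr)_{A_x}.
\]
This is zero by Lemma~\ref{dimension} $(1)$.
By induction, $H_k^A(W;V)=0$ whenever $W$ is a finite union of sets of the form $AB$.
Passing to the direct limit gives $H_k^A(X;V)=0$.
\end{proof}

\begin{lemma}\label{reduction}
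Suppose that $G$ is not EA.
Then there are a finitely generated non-EA subgroup $K<G$ and a surjection $K\to Q$ with EA kernel such that
\begin{itemize}
\item[$(i)$] $Q$ is torsion-free and satisfies a law,
\item[$(ii)$] every EA subgroup of $Q$ has Hirsch length at most $n$, and
\item[$(iii)$] the normalizer of every nontrivial EA subgroup of $Q$ is EA.
\end{itemize}
\end{lemma}

\begin{proof}
We make three extremal choices.

First, we choose a finitely generated non-EA subgroup $H_0<G$ with $\rho(H_0)$ maximal.
Then every finitely generated non-EA subgroup $H<H_0$ has a nonzero homomorphism to $\R$.
Indeed, $H$ is infinite, so it has no fixed point.
If it had no such homomorphism, Proposition~\ref{increase} would give a subgroup $N$, which is not EA because $H/N$ is EA.
A finitely generated non-EA subgroup $H'<N$ would satisfy $\rho(H')>\rho(H)\geq\rho(H_0)$, contrary to the choice of $H_0$.

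Second, we consider pairs $(H_1,R)$, where $H_1<H_0$ is finitely generated and not EA, and $R<G$ is an EA subgroup normalized by $H_1$.
By Lemma~\ref{Hirsch}, we can choose a pair with $h(R)$ maximal.

Third, we choose a finitely generated non-EA subgroup $K<H_1$ with $h(K\cap R)$ minimal.

Let $Q_0=KR/R\cong K/(K\cap R)$.
A subgroup of $K$ is EA if and only if its image in $Q_0$ is EA.
We verify two properties of $Q_0$.

$(a)$ {\it Every finitely generated non-EA subgroup of $Q_0$ has a nonzero homomorphism to $\R$.}
Such a subgroup is the image of a finitely generated non-EA subgroup $H<K$.
By the first choice, there is a nonzero homomorphism $\chi\colon H\to\R$.
Its kernel contains a finitely generated non-EA subgroup $H'$.
If $\chi$ were nonzero on $H\cap R$, then
\[
h(H'\cap R)\leq h(\ker\chi\cap R)<h(H\cap R)\leq h(K\cap R),
\]
contrary to the third choice.
So $\chi$ descends to the image of $H$.

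$(b)$ {\it An EA subgroup $A<Q_0$ which is normalized by a non-EA subgroup is locally finite.}
The preimage of $A$ in $KR$ is EA, has Hirsch length $h(R)+h(A)$, and is normalized by a finitely generated non-EA subgroup of $K$.
By the second choice, $h(A)=0$.

Let $T$ be the subgroup of $Q_0$ generated by all elements of finite order.
By $(a)$, any finitely many such elements generate an EA group.
Hence $T$ is EA.
It is normal in $Q_0$, so it is locally finite by $(b)$.
Therefore $Q=Q_0/T$ is torsion-free, and the kernel of $K\to Q$ is EA.
The law of $G$ holds in $Q$.
Property $(ii)$ follows from Lemma~\ref{Hirsch}, applied to preimages in $K$.
The preimage in $Q_0$ of a nontrivial EA subgroup of $Q$ is EA and is not locally finite, so $(iii)$ follows from $(b)$.
\end{proof}

We call a subset $S$ of a group {\it large} if it is finite and symmetric, contains $1$, and generates a non-EA subgroup.
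We write $S^k$ for the set of products of $k$ elements of $S$, with $S^0=\{1\}$.
The {\it $S^k$-conjugates} of $u$ are the elements $gug^{-1}$ with $g\in S^k$.
Let $m=m(n)$ be as in Theorem~\ref{HL}, and put
\[
L=mn,\qquad q=6L+1.
\]

\begin{lemma}\label{escape}
Let $Q$ be a group satisfying $(i)$, $(ii)$ and $(iii)$ of Lemma~\ref{reduction}, and let $S\subset Q$ be large.
\begin{itemize}
\item[$(1)$] For every $u\in Q-\{1\}$, some two $S^n$-conjugates of $u$ do not commute.
\item[$(2)$] For every $u\in Q-\{1\}$, the $S^L$-conjugates of $u$ generate a non-EA group.
\item[$(3)$] The set $v(S^q)$ is large.
\end{itemize}
\end{lemma}

\begin{proof}
$(1)$ Suppose that they all commute.
For $0\leq k\leq n$, let $A_k$ be generated by the $S^k$-conjugates of $u$.
These form an increasing sequence of $n+1$ finitely generated free abelian groups, with ranks between $1$ and $n$.
So $A_k$ and $A_{k+1}$ have the same rank for some $k<n$.
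For every $s\in S$, both $A_k$ and $sA_ks^{-1}$ then have finite index in $A_{k+1}$.
Hence $\langle S\rangle$ commensurates $A_k$, and conjugation defines a homomorphism
\[
\langle S\rangle\to\mathrm{GL}(A_k\otimes\Q).
\]
Its image is virtually solvable by Lemma~\ref{linear} $(1)$.
Every finitely generated subgroup of its kernel centralizes a finite index subgroup of $A_k$, and so is EA by $(iii)$.
Thus $\langle S\rangle$ is EA, a contradiction.

$(2)$ Suppose that they generate an EA group.
This group is torsion-free, so by Theorem~\ref{HL} it has a solvable subgroup $B$ whose index and derived length are at most $m$.
Let $u_0=u^{m!}$.
Then $u_0\neq1$, and all $S^L$-conjugates of $u_0$ lie in $B$.
Using $(1)$, we inductively choose $u_{j+1}$ to be a nontrivial commutator of two $S^n$-conjugates of $u_j$.
By induction on $j\leq m$, all $S^{L-jn}$-conjugates of $u_j$ lie in the $j$-th derived subgroup of $B$.
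Hence $u_m=1$, a contradiction.

$(3)$ The set $v(S^q)$ is finite, contains $1$, and is symmetric because $v(x_1,x_2,x_3,x_4)^{-1}=v(x_3,x_4,x_1,x_2)$.
Take $s\in S-\{1\}$.
Since $s^J\neq1$, $(1)$ gives $S^n$-conjugates $a,b$ of $s$ with $[a^J,b^J]\neq1$.
By $(1)$ again, two $S^n$-conjugates of $[a^J,b^J]$ have a nontrivial commutator $u$.
This element is a value of $v$ on $S^{2n}$-conjugates of $s$.
Since $n\leq L$, every $S^L$-conjugate of $u$ is a value of $v$ on $S^{3L}$-conjugates of $s$, and so belongs to $v(S^q)$.
By $(2)$, these elements generate a non-EA group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{Hirsch}, it is enough to show that $G$ is EA.
Suppose that it is not, and take $K\to Q$ as in Lemma~\ref{reduction}.
A subgroup of $K$ is EA if and only if its image in $Q$ is EA.
Hence, by Lemma~\ref{escape} $(3)$, if $S\subset K$ is large then so is $v(S^q)$.
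We start from a finite symmetric generating set $S_0$ of $K$ containing $1$, and define large sets by
\[
S_{j+1}=v(S_j^{\,q}).
\]

Let $C$ be the constant of Proposition~\ref{contraction} for $\varepsilon=1/(2q)$, and let $x_0$ be any point of $X$.
Given $x_j$, put $\delta_j=f_{S_j}(x_j)$.
Every element of $S_j^{\,q}$ moves $x_j$ by at most $q\delta_j$.
So Proposition~\ref{contraction} provides a point $x_{j+1}$ with
\[
d(x_j,x_{j+1})\leq Cq\delta_j\qquad\text{and}\qquad\delta_{j+1}\leq\delta_j/2 .
\]
Since $X$ is complete, $x_j$ converges to a point $x$, and
\[
f_{S_j}(x)\leq\delta_j+2d(x,x_j)\to0 .
\]
The orbit of $x$ is discrete, so $S_j$ fixes $x$ for all sufficiently large $j$.
Then $S_j$ generates a finite group, which is impossible since $\langle S_j\rangle$ is not EA.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
$(1)$ This follows from Theorems~\ref{main} and~\ref{HL}.

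$(2)$ The fundamental group acts freely and properly on the universal cover, which is a complete CAT(0) space of dimension $n$.
Finite groups of isometries have fixed points, so the fundamental group is torsion-free.
We apply Theorems~\ref{main} and~\ref{HL}, with $T=1$.

$(3)$ Virtually solvable groups satisfy a law.
Conversely, let $G$ be a discrete group of isometries of a Hadamard $n$-manifold, satisfying a law.
The action is proper, so by $(1)$ there is a locally finite normal subgroup $T$ with $G/T$ virtually solvable.
Every finite subgroup of $T$ fixes a point, and so embeds in $\mathrm{O}(n)$.
By Jordan's theorem, it has an abelian subgroup of index bounded in terms of $n$.
Taking an inverse limit over the finite subgroups, we see that $T$ is virtually abelian.
The largest solvable normal subgroup $T_0$ of $T$ therefore has finite index in $T$, and it is normal in $G$.
The centralizer of $T/T_0$ has finite index in $G/T_0$, and is a central extension of a virtually solvable group.
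Hence $G$ is virtually solvable.
\end{proof}

\begin{remark}\label{sharp}\rm
The action of $\Z^n$ on $\R^n$ attains the bound $h(G)\leq n$.
The integral Heisenberg group acts properly on the complex hyperbolic plane, so ``solvable'' cannot be replaced by ``abelian'' in Corollary~\ref{cor}.

Let $\mathfrak{A}_5$ be the alternating group of degree five.
The lamplighter group $\mathfrak{A}_5\wr\Z$ acts properly on a product of two trees and satisfies the law $[x,y]^{30}=1$, but it is not virtually solvable.
So the locally finite subgroup in Corollary~\ref{cor} $(1)$ is needed, even for finitely generated groups.

The group $\Z\wr(\mathfrak{A}_5\wr\Z)$ satisfies a law, has no nontrivial locally finite normal subgroup, and is not virtually solvable.
Being amenable, it acts properly on a Hilbert space (\cite{BCV}).
So Corollary~\ref{cor} $(1)$ fails in infinite dimension.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
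\begin{thebibliography}{99}

\bibitem{Bacak}
M. Ba\v{c}\'ak, {\it Convex analysis and optimization in Hadamard spaces}, De Gruyter, 2014.

\bibitem{BE}
W. Ballmann and P. Eberlein, Fundamental groups of manifolds of nonpositive curvature, {\it J. Differential Geom.} 25 (1987), 1--22.

\bibitem{BCV}
M. E. B. Bekka, P.-A. Cherix and A. Valette, Proper affine isometric actions of amenable groups, in {\it Novikov conjectures, index theorems and rigidity, Vol.~2}, Cambridge Univ. Press, 1995, 1--4.

\bibitem{BH}
M. R. Bridson and A. Haefliger, {\it Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BK}
M. R. Bridson and P. H. Kropholler, Dimension of elementary amenable groups, {\it J. Reine Angew. Math.} 699 (2015), 217--243.

\bibitem{CL}
P.-E. Caprace and A. Lytchak, At infinity of finite-dimensional CAT(0) spaces, {\it Math. Ann.} 346 (2010), 1--21.

\bibitem{Hillman}
J. A. Hillman, Elementary amenable groups and 4-manifolds with Euler characteristic 0, {\it J. Austral. Math. Soc. Ser. A} 50 (1991), 160--170.

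\bibitem{HL}
J. A. Hillman and P. A. Linnell, Elementary amenable groups of finite Hirsch length are locally-finite by virtually-solvable, {\it J. Austral. Math. Soc. Ser. A} 52 (1992), 237--241.

\bibitem{HIJKW}
J. Hou, H. Izeki, R. Ji, A. Karlsson and Y. Wu, Torsion subgroups and fixed-point rigidity in CAT(0) geometry, arXiv:2603.26158.

\bibitem{Ivanov}
S. Ivanov, On Helly's theorem in geodesic spaces, {\it Electron. Res. Announc. Math. Sci.} 21 (2014), 109--112.

\bibitem{Izeki}
H. Izeki, Isometric group actions with vanishing rate of escape on CAT(0) spaces, {\it Geom. Funct. Anal.} 33 (2023), 170--244.

\bibitem{IK}
H. Izeki and A. Karlsson, Torsion groups of subexponential growth cannot act on finite-dimensional CAT(0)-spaces without a fixed point, arXiv preprint, 2024.

\bibitem{Kato}
M. Kato, On groups whose actions on finite-dimensional CAT(0) spaces have global fixed points, arXiv preprint, 2018.

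\bibitem{Kleiner}
B. Kleiner, The local structure of length spaces with curvature bounded above, {\it Math. Z.} 231 (1999), 409--456.

\bibitem{LS}
U. Lang and V. Schroeder, Kirszbraun's theorem and metric spaces of bounded curvature, {\it Geom. Funct. Anal.} 7 (1997), 535--560.

\bibitem{OP}
D. Osajda and P. Przytycki, Tits alternative for 2-dimensional CAT(0) complexes, {\it Forum Math. Pi} 10 (2022).

\bibitem{Platonov}
V. P. Platonov, Linear groups with identical relations, {\it Dokl. Akad. Nauk BSSR} 11 (1967), 581--582.

\bibitem{SW}
M. Sageev and D. T. Wise, The Tits alternative for CAT(0) cubical complexes, {\it Bull. London Math. Soc.} 37 (2005), 706--710.

\bibitem{Schillewaert}
J. Schillewaert, A local-to-global fixed point theorem for CAT(0) spaces with a uniform elliptic gap, arXiv:2610.41468.

\bibitem{Stammbach}
U. Stammbach, On the weak homological dimension of the group algebra of solvable groups, {\it J. London Math. Soc.} (2) 2 (1970), 567--570.

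\bibitem{Tits}
J. Tits, Free subgroups in linear groups, {\it J. Algebra} 20 (1972), 250--270.

\bibitem{Wehrfritz}
B. A. F. Wehrfritz, {\it Infinite linear groups}, Springer, 1973.

\end{thebibliography}

\end{document}
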